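\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}

\title{On Self-Excited Pulsations of an Inviscid Gaseous Star with Radiative Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study radial motions of an inviscid self-gravitating ideal gas with a physical
vacuum boundary, governed by the Euler-Poisson equations and the equation of
radiative diffusion. For a class of opacities and adiabatic exponents near
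Eddington's standard model, we prove that the star has an exactly time-periodic
motion which is an attracting limit cycle. Weaker and stronger oscillations stay
smooth for all time and converge to it exponentially. Its amplitude is determined
by an explicit integral of the opacity and does not vanish with the perturbation
parameter. This is a rigorous instance of Eddington's valve mechanism. We also
prove that, for every $\gamma>4/3$, arbitrarily weak radiative diffusion with a
power-law opacity matched to $\gamma$ makes the Lane-Emden star asymptotically
stable among classical radial solutions. No viscosity is used.
\end{abstract}

\section{Introduction}

A spherical star in which energy is carried by radiation obeys
\begin{eqnarray}
&&\rho_t+u\rho_r+\rho\Big(u_r+\frac{2u}{r}\Big)=0,\nonumber\\
&&\rho(u_t+uu_r)+P_r=-\frac{\rho m}{r^2},\qquad m=\int_0^r\rho\,r^2dr,\nonumber\\
&&c_V\rho(T_t+uT_r)+P\Big(u_r+\frac{2u}{r}\Big)=\ell\rho+
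\frac{\ell}{r^2}\Big(\frac{r^2(T^{n+1})_r}{\kappa(T)\rho}\Big)_r.\label{euler}
\end{eqnarray}
The density $\rho$, the temperature $T$ and the pressure are related by $P=\rho T$,
and the adiabatic exponent is $\gamma=1+1/c_V$. In our units the gravitational
constant is $1/4\pi$. The constant $\ell>0$ is the energy produced per unit mass and
time. The last term is radiative diffusion for an opacity proportional to
$T^{3-n}\kappa(T)$. When $\ell=0$ and the entropy is constant, (\ref{euler}) is the
Euler-Poisson system with $P\propto\rho^\gamma$.

We work in one of two settings, with $\ell>0$ arbitrary but fixed.
\begin{itemize}
\item[(P)] $n=3$, $c_V=3-\mu\theta$, $\kappa(T)=1+\mu k(T)$. The function
$k\in C^\infty(\mathbb{R})$ and the number $\theta>0$ are fixed, and $\mu>0$ is small.
\item[(S)] $0<n<3$, $c_V=n$, $\kappa=1$. Here $\gamma=1+1/n$ is any number above $4/3$.
\end{itemize}
For $\mu=0$, (P) is Eddington's standard model \cite{Edd26}, with constant opacity and
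uniform energy production, for a gas with $\gamma=4/3$.

The following facts on the Lane-Emden equation are classical \cite{Chandra}.

\begin{Lemma}\label{LE}
Let $0<n\leq3$. The radial solution of $(n+1)\triangle\bar T+\bar T^n=0$,
$\bar T(0)=1$, is a smooth decreasing function of $r^2$ up to a finite radius $R$,
where $\bar T=0$ and $\bar T_r<0$. If $\kappa=1$, then $\bar T$, $\bar\rho=\bar T^n$,
$\bar P=\bar T^{n+1}$, $u=0$ is an equilibrium of (\ref{euler}).
\end{Lemma}

We fix this star, and we only consider motions having its mass $M=m(R)$.\\

Let us recall how the problem arose. Eddington \cite{Edd18} explained the Cepheid
variables as radial oscillations and wrote down the linear adiabatic equation. Since
heat leaks out of a pulsating star, something must maintain the motion, and he proposed
that the opacity acts as a valve \cite{Edd26}. The valve was located in the ionization
zones by Zhevakin \cite{Zhe} and Baker and Kippenhahn \cite{BK}. That the pulsation
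should be a limit cycle was suggested by Krogdahl \cite{Kro} with a model of van der Pol
type. It was observed numerically by Christy \cite{Christy} and described by formal
amplitude equations in \cite{BG}.

The mathematical justification of the pulsation theory has dealt with $\ell=0$.
Makino \cite{Makino}, following \cite{HLMY}, used the Nash-Moser theorem to construct
solutions with a physical vacuum boundary which follow a linear oscillation on a given
finite time interval, when $\gamma/(\gamma-1)$ is an integer. Jang \cite{Jang16} removed
the restriction on $\gamma$. Stability for $\gamma>4/3$ was proved by Rein \cite{Rein}
conditionally on the existence of global solutions; for instability see
\cite{Jang14,LinWu}. Global smooth solutions converging to a star have been obtained
with the help of viscosity \cite{LXZ,HLZ}, and a viscous radiative model is studied in
\cite{Liu}. Away from vacuum, it goes back to Slemrod \cite{Slemrod} that heat conduction
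alone can prevent shocks in small one-dimensional motions. We know of no earlier proof
that the equations of a star possess an attracting pulsation, nor of asymptotic stability
of an inviscid star through heat conduction.\\

Taking $m\in[0,M]$ as the independent variable and putting $V=1/\rho$, we write
(\ref{euler}) as
\begin{eqnarray}
&&r_{tt}+r^2P_m+\frac{m}{r^2}=0,\qquad V=r^2r_m,\qquad PV=T,\nonumber\\
&&-\frac{\ell\,r^4(T^{n+1})_m}{\kappa(T)}=\int_0^m(\ell-c_VT_t-PV_t)\,dm,\label{lag}
\end{eqnarray}
with $r=0$ at $m=0$ and $P=T=0$ at $m=M$.\\

{\bf Notational Remark}\ Barred letters refer to the equilibrium, as functions of $m$.
We put $q=M-m$ and $\omega=m/\bar r^3$. Then
$$\bar r^3\asymp m,\quad \bar P\asymp q,\quad \bar P_m=-\omega/\bar r,\quad
\bar V=\bar P^{-\frac{n}{n+1}}\lesssim q^{-3/4},\quad \bar T=\bar P\bar V.$$
The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ never depend on $\mu$ or on time.
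We use the operators
$$I\sigma=\frac1{\bar r^3}\int_0^m\bar V\sigma\,dm,\qquad N\sigma=I(\bar P\sigma),
\qquad J\sigma=\bar r(\bar P\sigma)_m,$$
and the products
$$\ip fg=\int_0^Mfg\,\bar r^2dm,\qquad(\sigma,\tau)=\int_0^M\sigma\tau\,\bar T\,dm,$$
whose norms are $\|\cdot\|$ and $\|\cdot\|_*$.\\

In the setting (P) the radius will change by a finite factor, so we scale it out, as for
the homologous solutions of \cite{GW,HJ}. Write
$$V=\lambda(t)^3\bar V(1+\sigma),\qquad T=\lambda(t)^{-1}\bar T(1+\tau).$$
Then $r=\lambda\bar rz$ and $P=\lambda^{-4}\bar P\Pi$, where
$$y=I\sigma,\qquad z=(1+3y)^{1/3},\qquad \Pi=\frac{1+\tau}{1+\sigma}.$$
The scale is fixed by the condition $\ip y1=0$, that is, by
$\lambda^3\|1\|^2=\int r^3\bar r^{-1}dm$. Let $ds=\lambda^{-3/2}dt$, let a prime or
$\partial$ denote $\partial/\partial s$, and put
$$\xi=\frac1\lambda,\qquad\nu=\frac{\lambda'}{\lambda},\qquad a=\lambda^2\lambda_{tt},
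\qquad\Lambda=\frac{\xi^{5/2}}{\ell}.$$
Then
\begin{equation}
\xi'=-\nu\xi,\qquad\nu'=\tfrac12\nu^2+a,\label{xinu}
\end{equation}
and $\lambda^2(\lambda z)_{tt}=z''+\frac12\nu z'+az$. So (\ref{lag}) becomes the equation
$\fP(\xi,\nu;W)=0$ for $W=(\sigma,\tau,a)$, where
\begin{eqnarray}
\fP_1&=&y''-2z^{-3}y'^2+\tfrac12\nu y'+az^3+z^4J\Pi+\omega,\nonumber\\
\fP_2&=&z^4J\big((1+\tau)^{n+1}\big)+\kappa\,\big(\omega-\Lambda
N[c_V\tau'+\Pi\sigma'+\mu\theta\nu(1+\tau)]\big),\label{P}
\end{eqnarray}
and $\kappa=1+\mu k(\xi\bar T(1+\tau))$. In the setting (S) we use the same formulas with
$\lambda=1$, $s=t$ and $\mu=\nu=a=0$. We call $W$ {\it constrained} if $\ip y1=0$ in the
setting (P), and if $a=0$ in the setting (S). Since $J1=-\omega$, we have
$\fP(\xi,\nu;0)=O(\mu)$, together with all derivatives in $\xi,\nu$.\\

What we aim at is, roughly, the following.\\

{\bf Main Goal}\ {\it In the setting (P), for suitable $k,\theta$ and all small $\mu$,
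there is a time-periodic solution
$$r(t,m)=\lambda(t)\,\bar r(m)\,(1+O(\mu)),$$
where the oscillation of $\lambda$ is bounded below independently of $\mu$. All motions
starting from a whole range of amplitudes are global and converge to it.}\\

The precise statement is Theorem 1 in Section 3. The global Cauchy problem in the setting
(S) is solved by Theorem 2 in Section 5. Both rest on a Lyapunov functional for the
linearized equation, which gives uniform exponential decay although the damping of sound
degenerates at the vacuum. We shall differentiate the equations only in time. For this
reason the fractional powers at the boundary, which forced the restriction on $\gamma$ in
\cite{Makino}, cause no trouble.

\section{Analysis of the linearized equation}

We use the chain of spaces
$$E_0=\fX=L^2(\bar r^2dm),\quad E_1=L^3(dm),\quad E_2=L^5(dm),\quad E_3=\fC=C[0,M].$$
The letter $E$ stands for any of them. We put
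$$J^{-1}f=-\frac1{\bar P}\int_m^M\frac{f}{\bar r}\,dm,\qquad\fA=J^{-1}\fC,\qquad
\|\alpha\|_{\fA}=\|J\alpha\|_{\fC},\qquad\mathcal D=\bar r\bar P\partial_m.$$

\begin{Lemma}\label{ops}
1) $\|\alpha\|_E\lesssim\|J\alpha\|_E$ and $\int\alpha^2dm\lesssim\|J\alpha\|^2$.
The space $\fA$ is a Banach algebra containing $\bar P$, smooth functions act smoothly on
it, and $\|J(\alpha\beta)\|_E\lesssim\|\alpha\|_{\fA}\|J\beta\|_E$.

2) $I$ is bounded on $\fA$, and $\bar T^{-1}\mathcal DI$ is bounded from $\fA$ to $\fC$.

3) $\|I\alpha\|_{E_{i+1}}+\|N\alpha\|_{E_{i+1}}\lesssim\|J\alpha\|_{E_i}$ for $i=0,1,2$.
Moreover
$$|I\sigma|\lesssim m^{-1/2}q^{-3/8}\|\sigma\|_*,\qquad\|N\eta\|^2\lesssim(\bar P\eta,\eta).$$

4) $\ip{J\alpha}{I\sigma}=-(\alpha,\sigma)$, and
$\|N(\alpha\sigma)\|_E\lesssim\|\alpha\|_{\fA}\|I\sigma\|_E$.
\end{Lemma}

{\bf Proof}\ H\"older's inequality gives
\begin{equation}
|J^{-1}f|\lesssim m^{-1/6}q^{-1/2}\|f\|,\qquad
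|J^{-1}f|\lesssim q^{-1/p}\|f\|_{L^p}\quad(p=3,5).\label{holder}
\end{equation}
With Hardy's inequality at $q=0$, this gives the first two bounds of 1). The space $\fA$
consists of the $\alpha\in\fC\cap C^1(0,M)$ with $\mathcal D\alpha\in\fC$. The rest of 1)
follows because $\mathcal D$ is a derivation and
$J(\alpha\beta)=\alpha J\beta+(\mathcal D\alpha)\beta$.

If $y=I\sigma$, then $\mathcal Dy=\bar T(\sigma-3y)/\bar r^2$, and $3y$ is an average of
$\sigma$ over $[0,m]$. An element of $\fA$ is a $C^1$ function of $\bar r^2$ near the
center. This gives 2).

By (\ref{holder}) and $\bar V\lesssim q^{-3/4}$, the functions $IJ^{-1}f$ and $NJ^{-1}f$
are $O(m^{-1/6}q^{-1/4})$ for $f\in E_0$, are $O(q^{-1/12})$ for $f\in E_1$, and are
continuous for $f\in E_2$. The other two bounds of 3) follow from the Schwarz inequality,
since $\bar V^2/\bar T\lesssim q^{-7/4}$ and $\int_0^m\bar Vdm=\bar r^3/3$.

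Finally $\bar V\sigma=(\bar r^3y)_m$. Integration by parts gives the identity in 4), and
also
$$N(\alpha\sigma)=\bar P\alpha y-\bar r^{-3}\int_0^m\bar r^2(J\alpha)y\,dm.$$
The operator $f\mapsto\bar r^{-3}\int_0^m\bar r^2f\,dm$ is bounded on each $E$.
$\blacksquare$\\

Put $\Gamma=1+1/n$. For $A\in\fA$ and $y=I\sigma$ let
$$\cL_Ay=-\Gamma J(A\sigma)-4\omega y,\qquad
Q_A(y)=\Gamma(A\sigma,\sigma)-4\ip{\omega y}y.$$
Then $\cL_1$ is Eddington's pulsation operator with the exponent $\Gamma$, that is, the
operator $\cL$ of \cite{Makino}. Note that $1=I3$ and $\cL_11=(3\Gamma-4)\omega$.

\begin{Lemma}\label{coer}
If $n<3$, then $\|\sigma\|_*^2\lesssim Q_1(y)$. If $n=3$, then $Q_1\geq0$ vanishes only
on the constants, and $\|\sigma\|_*^2\lesssim Q_1(y)+\ip y1^2$.
\end{Lemma}

{\bf Proof}\ We have $\ip{\omega y}y=\int\bar P(\bar r^3y^2)_mdm=2(\sigma,y)-3(y,y)$. Hence
$$Q_1(y)=(\Gamma-\tfrac43)\|\sigma\|_*^2+\tfrac43\|\sigma-3y\|_*^2,$$
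and $\sigma-3y=\bar r^3y_m/\bar V$. For $n=3$ it remains to note that
$I:L^2(\bar Tdm)\to\fX$ is a Hilbert-Schmidt operator by Lemma \ref{ops}, 3).
$\blacksquare$\\

From now on $w=(\sigma,\tau,a)$ is a smooth function of $s$ with values in
$\fA\times\fA\times\mathbb{R}$, and $y=I\sigma$. At each time we put
\begin{eqnarray*}
|w|_j&=&\textstyle\sum_{i\leq j}(\|\partial^i\sigma\|_{\fA}+\|\partial^i\tau\|_{\fA}
+|\partial^ia|),\\
e(w)^2&=&\|y'\|^2+\|\sigma\|_*^2+\|J\tau\|^2+\|N\tau'\|^2+a^2,\\
{[w]_E}&=&\|J\sigma\|_E+\|J\tau\|_E+\|y'\|_E+\|N\tau'\|_E+|a|.
\end{eqnarray*}
The variables $\xi$ and $\Lambda$ always range over fixed compact subsets of $(0,\infty)$.
A {\it linearized operator of size $\delta$} is an operator $\fL=\fL^0+\mathcal R$, where
\begin{eqnarray}
\fL^0_1w&=&y''+a+J(\tau-A\sigma)-4\omega y,\nonumber\\
\fL^0_2w&=&(n+1)J\tau-4\omega y-\Lambda g',\qquad g=N\eta,\quad\eta=n\tau+A\sigma,\label{L0}
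\end{eqnarray}
and
$$\|A-1\|_{\fA}+\|A'\|_{\fA}+|\Lambda'|\leq\delta,\quad\|\mathcal Rw\|\leq\delta e(w),
\quad\|\mathcal Rw\|_E\leq\delta[w]_E.$$
An average of such operators with the same $\Lambda$ is again one.

\begin{Proposition}\label{struct}
If $|\mu|+|\nu|+|\hat W|_1\leq\delta$ is small, then $\fL=D_W\fP(\xi,\nu;\hat W)$ is a
linearized operator of size $C\delta$. It depends smoothly on $(\xi,\nu,\hat W,\hat W')$.
Each of its partial derivatives of order $\geq1$ with respect to these arguments, applied
to $w$, is $O([w]_E)$ in $E$.
\end{Proposition}

{\bf Proof}\ Take $A=\hat z^4\hat\Pi/(1+\hat\sigma)$. The variation of $\Pi$ with respect
to $\sigma$ contributes
$$-\hat z^4J\big(\hat z^{-4}A\sigma\big)=-J(A\sigma)+\hat z^{-4}(\mathcal D\hat z^4)A\sigma,$$
and $\mathcal D\hat z^4$ is $\bar T$ times a small element of $\fC$ by Lemma \ref{ops}, 2).
The variation of $z^4$ is $4\hat zy$, which produces the terms $-4\omega y$. Going through
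the other terms of (\ref{P}), we see that $\mathcal Rw$ is a finite sum of products of an
$\alpha\in\fC$ with one of
\begin{equation}
a,\quad y,\quad y',\quad\tau,\quad J\tau,\quad\bar T\sigma,\quad N\tau',\quad
N(\beta\tau),\quad N(\beta\sigma),\quad N(\beta\sigma'),\label{list}
\end{equation}
where $\beta\in\fA$. The coefficients $\alpha,\beta$ are smooth functions of
$(\mu,\xi,\nu,\hat W,\hat W')$, and each product vanishes when $\mu=\nu=0$ and
$\hat W=\hat W'=0$. By Lemma \ref{ops}, each item of (\ref{list}) is $O(e(w))$ in $\fX$ and
$O([w]_E)$ in $E$. The derivatives of $\fL$ consist of such products and of terms
$J(\beta\sigma)$. $\blacksquare$\\

Solving (\ref{L0}) for $J\tau$ and then for $J\sigma$, we get, for small $\delta$,
\begin{equation}
[w]_E\lesssim|a|+\|y\|_E+\|y'\|_E+\|y''\|_E+\|N\tau'\|_E+\|\fL w\|_E.\label{ell}
\end{equation}

The next proposition is the heart of the paper.

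\begin{Proposition}\label{damp}
Let $\fL$ be a linearized operator of sufficiently small size $\delta$. There is a
quadratic functional
$$\cE(w)\asymp\|y'\|^2+\|\sigma\|_*^2+(\bar P\tau,\tau)\lesssim e(w)^2$$
such that every constrained $w$ satisfies
$\cE(w)'+c\,e(w)^2\leq C\|\fL w\|^2$, with positive constants $c,C$.
\end{Proposition}

{\bf Proof}\ Put $f=\fL^0w$, $e=e(w)$, $e_1^2=\|y'\|^2+\|\sigma\|_*^2$ and
$$D=(\bar P\eta,\eta)=-\ip{J\eta}g.$$
Let $\cO$ denote any quantity bounded by $C(\delta e+\|f\|)(e+\|f\|)$. We have
\begin{equation}
\|g\|^2\lesssim D,\qquad|(\eta,\varsigma)|^2\leq D\int\bar V\varsigma^2dm.\label{gD}
\end{equation}
With $Z=y'+\Lambda g$ and $f_3=f_1-f_2+\Lambda'g$, the system (\ref{L0}) reads
\begin{eqnarray}
y''+a+\cL_Ay+\tfrac1nJ\eta&=&f_1,\label{A}\\
Z'+a-J\eta&=&f_3.\label{B}
\end{eqnarray}
In the setting (P) we pair these equations with $1$. Using $\ip y1=0$ and $\cL_11=0$, we
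get, up to errors $O(\delta e+\|f\|)$,
$$n\,a\|1\|^2=-\ip{J\eta}1=3(\eta,1),\qquad\ip Z1'=-(n+1)a\|1\|^2.$$
In particular $a^2\lesssim D+\cO$ in both settings.\\

{\it Step 1. The dissipation.} Let
$$\cE_1=\frac12\|y'\|^2+\frac12Q_A(y)+\frac1{2n}\|Z\|^2-\frac{\ip Z1^2}{2n(n+1)\|1\|^2},$$
where the last term is omitted in the setting (S). By Lemma \ref{coer},
$\cE_1\asymp e_1^2+\|g\|^2$. Pair (\ref{A}) with $y'$ and (\ref{B}) with $Z/n$, and add.
The terms $\ip{J\eta}{y'}$ cancel, and the term $a\ip Z1/n$ is removed by the last part of
$\cE_1$. We obtain
\begin{equation}
\cE_1'=-\frac\Lambda nD+\cO.\label{step1}
\end{equation}

{\it Step 2. The interior.} Put $Y=\bar r^3y$ and $\varpi=\bar P/\bar V$, so that
$\|\sigma\|_*^2=\int\varpi Y_m^2dm$. Since $\varpi\asymp q^{1+n/(n+1)}$, Hardy's inequality
gives $\int_{M/2}^M\varpi q^{-2}Y^2dm\lesssim\|\sigma\|_*^2$.

For small $\delta_1>0$ take a smooth $\chi(m)\in[0,1]$ which equals $1$ for
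$q\geq\delta_1$, vanishes near $q=0$, and satisfies $q|\chi_m|\leq\delta_1$. Below, $o(1)$
refers to $\delta_1\to0$. We have $\chi y=I\sigma_\chi$ with
$\|\sigma_\chi-\chi\sigma\|_*=o(1)\|\sigma\|_*$. By Lemma \ref{ops}, 3),
$\|(1-\chi)y\|=o(1)\|\sigma\|_*$. In the setting (P) this gives
$\ip{\chi y}1=o(1)\|\sigma\|_*$. Hence Lemma \ref{coer} and the identity
$$\ip{\cL_Ay}{\chi^2y}=Q_A(\chi y)-\Gamma\int A\varpi\chi_m^2Y^2dm$$
show that
$$\|\chi\sigma\|_*^2+\|y\|^2\leq C\ip{\cL_Ay}{\chi^2y}+o(1)\|\sigma\|_*^2,$$
where $C$ does not depend on $\delta_1$. The difference of (\ref{A}) and (\ref{B}) is
$$\cL_Ay=-\Gamma J\eta+(\Lambda g)'+f_1-f_3.$$
Pair it with $\chi^2y=I\varsigma$. As $\varsigma$ vanishes near the surface,
$\int\bar V\varsigma^2dm\leq C(\delta_1)\|\sigma\|_*^2$. By (\ref{gD}),
\begin{equation}
\|\chi\sigma\|_*^2+\|y\|^2\leq C\ip{\Lambda g}{\chi^2y}'+o(1)e_1^2
+C(\delta_1)D^{1/2}e_1+\cO.\label{step2}
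\end{equation}

{\it Step 3. The surface.} We use a multiplier of Morawetz type. By (\ref{A}) and
(\ref{B}), the function $\Xi=\Gamma y'+\Lambda g/n$ satisfies
$$\Xi'+\Gamma a+\cL_Ay=f_1+f_3/n.$$
Let $p(m)$ be smooth, with $p=0$ near $m=0$ and $p=q$ near $m=M$. Let $p_0(m)$ be smooth
and constant near both ends. Put
$$\phi=\bar r^{-3}(pY_m+p_0Y),\qquad\mathcal M=\ip\Xi\phi.$$
Then $\|\phi\|\lesssim\|\sigma\|_*$. We compute
$\mathcal M'=\ip{\Xi'}\phi+\ip\Xi{\phi'}$ by integration by parts in $m$. No boundary terms
appear, because $\sigma,\sigma'$ are bounded. First,
$$\ip{y'}{\phi'}=\int\Big(p_0-\frac{p_m}2+\frac{2p\,\bar r_m}{\bar r}\Big)\bar r^2y'^2dm.$$
Secondly,
\begin{eqnarray*}
\ip{J(A\sigma)}\phi&=&\int(A\varpi Y_m)_m(pY_m+p_0Y)\,dm\\
&=&-\int\Big(p_0+\frac{p_m}2-\frac p2(\log A\varpi)_m\Big)A\bar T\sigma^2dm+O(\|y\|e_1).
\end{eqnarray*}
Thirdly, $\ip g{\phi'}=O(D^{1/2}e_1)$, because $(\bar r^3g)_m=\bar T\eta$ and
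$p^2\bar T\lesssim\bar P$.

As $m\to M$, the first bracket tends to $p_0+\frac12$ and the second to
$p_0+\frac n{2(n+1)}+O(\delta)$, and $\frac n{2(n+1)}\leq\frac38$. Take $p_0=-7/16$ near $M$,
$p_0\geq-7/16$ everywhere, and $p_0$ large away from $M$. Then the first bracket is
$\geq1/32$ on $[0,M]$. The second is bounded, and is $\leq-1/32$ in a fixed neighborhood of
$M$. For small $\delta_1$ it follows that
$$e_1^2\leq C\mathcal M'+C(\|\chi\sigma\|_*^2+\|y\|^2+a^2+D)+\cO.$$
We insert (\ref{step2}) and fix $\delta_1$ small. This gives a combination $\cE_2$ of
$\mathcal M$ and $\ip{\Lambda g}{\chi^2y}$ such that
\begin{equation}
|\cE_2|\lesssim\cE_1,\qquad\cE_2'+e_1^2\leq CD+\cO.\label{step3}
\end{equation}

{\it Step 4. The temperature.} Pair the second equation of (\ref{L0}) with $J\tau$. By
Lemma \ref{ops}, 4),
$$-\ip{g'}{J\tau}=n(\bar P\tau',\tau)-\ip{J(\bar PA\tau)}{y'}+(\bar PA'\sigma,\tau).$$
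So $\cE_3=n\Lambda(\bar P\tau,\tau)$ satisfies
\begin{equation}
\cE_3'+\|J\tau\|^2\leq Ce_1^2+\cO.\label{step4}
\end{equation}
The same equation gives $\|N\tau'\|\lesssim\|J\tau\|+e_1+\|f\|$.\\

Now take $\cE=C_1\cE_1+C_2\cE_2+\cE_3$ with $C_1\gg C_2\gg1$. Since
$\|g\|^2\lesssim\cE_3+e_1^2$, it has the stated size. By (\ref{step1}), (\ref{step3}) and
(\ref{step4}), $\cE'+ce^2\leq\cO$. As $\|f\|\leq\|\fL w\|+\delta e$, the assertion follows
for small $\delta$. $\blacksquare$

\begin{Proposition}\label{high}
There is $b>0$, and for each $K\geq8$ there is $\delta>0$, with the following property.
Let $\fL$ be a linearized operator of size $\delta$ for $s_0\leq s\leq s_1$. Let $w$ be
constrained and satisfy
\begin{equation}
\|\fL\partial^jw\|_E\leq\Phi(s)+\delta\sum_{i\leq\min(j,K-1)}[\partial^iw]_E\label{hyp}
\end{equation}
for all $j\leq K$ and all four spaces $E$. Then
$$|w|_{K-7}(s)\lesssim e^{-b(s-s_0)}|w|_{K+1}(s_0)
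+\sup_{s_0\leq s'\leq s}e^{-b(s-s')}\Phi(s').$$
\end{Proposition}

{\bf Proof}\ By (\ref{ell}) and (\ref{hyp}),
$\sum_{i<K}[\partial^iw]_{\fX}\lesssim\sum_{i\leq K}e(\partial^iw)+\Phi$. We apply
Proposition \ref{damp} to each $\partial^jw$ and absorb the terms containing $\delta$. Then
$\mathcal F=\sum_{j\leq K}\cE(\partial^jw)$ satisfies
$\mathcal F'+4b\mathcal F\leq C\Phi^2$. So $\mathcal F^{1/2}+\Phi$ obeys the asserted bound.

Pairing $\fL_1w$ with $1$ gives $|a|\lesssim\cE(w)^{1/2}+\|\fL w\|+\delta[w]_{\fX}$. Also
$\|y''\|^2+\|N\tau'\|^2\lesssim\cE(w')$. Hence (\ref{ell}) and (\ref{hyp}) give
$[\partial^iw]_{E_0}\lesssim\mathcal F^{1/2}+\Phi$ for $i\leq K-1$. By Lemma \ref{ops}, 3),
each further use of (\ref{ell}) and (\ref{hyp}) passes from $E_i$ to $E_{i+1}$ at the cost
of two derivatives. After three such steps we reach $\fC$. $\blacksquare$\\

{\bf Remark}\ Let $\fL$ be as in Proposition \ref{struct}, or an average of such operators,
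with $|\mu|+|\nu|+|\hat W|_{K+1}$ small. Suppose that $\xi,\nu$ obey (\ref{xinu}) with an
acceleration whose derivatives up to the order $K$ are small. By the Leibniz rule,
(\ref{hyp}) holds for a solution of $\fL w=f$, up to a constant factor in $\Phi$, whenever
\begin{equation}
\|\partial^jf\|_{\fC}\leq\Phi+\delta'\sum_{i<j}|\partial^ia|\qquad(j\leq K)\label{hyp2}
\end{equation}
with a small $\delta'$.

\section{Statement of the main result}

By a {\it motion} we mean a solution of (\ref{lag}) for which $\sigma,\tau$ are $C^\infty$
functions of time with values in $\fA$. Initial values of $(r,r_t,T)$ are called
{\it admissible} if some function of this class takes these values and satisfies
(\ref{lag}) to infinite order at $t=0$. This is the usual compatibility condition. The
equations determine all time derivatives at $t=0$ from the data, so $|W|_K(0)$ is a measure
of the data. We show in Section 5 that admissible data are plentiful, and that motions are
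classical solutions with a physical vacuum boundary.\\

Consider the setting (P). Put
$$\psi=-NJ^{-1}1=I\Big(\int_m^M\frac{dm}{\bar r}\Big),\qquad
\Psi=\psi-\frac{\ip\psi1}{4\|1\|^2},$$
and define two functions of $\xi>0$ by
\begin{equation}
F(\xi)=\frac{\ip{\omega k(\xi\bar T)}1}{4\|1\|^2},\qquad
B(\xi)=\frac{\xi\partial_\xi\ip{\omega k(\xi\bar T)}\Psi-\theta\ip{N1}1}{4\|1\|^2}.
\label{FB}
\end{equation}
The first term of $B$ expresses the valve, and the second the leakage of heat. It will turn
out that $\xi=1/\lambda$ and
$$\zeta=-\lambda_t/\sqrt\mu$$
follow the Li\'enard equation
\begin{equation}
\frac{d\xi}{d\vartheta}=\zeta,\qquad
\frac{d\zeta}{d\vartheta}=-F(\xi)+\frac{\sqrt\mu}\ell\,\xi^2B(\xi)\zeta,\qquad
d\vartheta=\sqrt\mu\,\xi^2dt,\label{lienard}
\end{equation}
up to a small error. We make the following assumption.\\

{\bf (H)}\ {\it There are $0<\xi_-<\xi_0<\xi_+$ such that $(\xi-\xi_0)F(\xi)>0$ on
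$[\xi_-,\xi_+]\setminus\{\xi_0\}$. Put
$$H(\xi,\zeta)=\frac{\zeta^2}2+\int_{\xi_0}^\xi F,\qquad
\mathfrak M(h)=\oint_{H=h}\xi^2B(\xi)\,\zeta\,d\xi,$$
for $\xi_-\leq\xi\leq\xi_+$, the curves being oriented clockwise. There are
$0<h_1<h_*<h_2<H(\xi_\pm,0)$ such that $\mathfrak M>0$ on $[h_1,h_*)$, $\mathfrak M<0$ on
$(h_*,h_2]$, and $d\mathfrak M/dh<0$ at $h_*$.}

\begin{Theorem}
Assume (P) and (H). Let $\ell>0$, an integer $\fn\geq2$ and $C_0>0$ be given. There are
$K$ and $\mu_0,c>0$ such that the following holds for $0<\mu<\mu_0$.

1) The equations (\ref{lag}) have a non-constant time-periodic solution $(r_*,T_*)$, for
which $\sigma,\tau$ are $C^{\fn}$ in time with values in $\fA$. It satisfies
$$r_*=\frac{\bar r(m)}{\xi_*(t)}(1+O(\mu)),\qquad T_*=\xi_*(t)\bar T(m)(1+O(\mu))$$
uniformly on $[0,M]$. The point $(\xi_*,\zeta_*)$ stays within $O(\sqrt\mu)$ of the curve
$H=h_*$ and goes round it once in each period. The period is
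$$\frac1{\sqrt\mu}\oint_{H=h_*}\frac{d\xi}{\xi^2\zeta}+O(1).$$

2) Let admissible data satisfy $|W|_K(0)\leq C_0\mu$ and $h_1\leq H(\xi,\zeta)\leq h_2$.
Then there is a unique motion with these data, and it exists for all $t\geq0$. For some
$t_0$ and $C=C(\mu)$ it satisfies
$$\sup_m\Big(\Big|\frac r{r_*}-1\Big|+\Big|\frac\rho{\rho_*}-1\Big|
+\Big|\frac T{T_*}-1\Big|+|r_t-r_{*t}|\Big)\leq Ce^{-c\mu t},$$
where the starred functions are taken at the time $t-t_0$.
\end{Theorem}

The hypothesis holds for the simplest opacity with a bump. Put
$$\alpha_j=\ip{\omega\bar T^j}1,\qquad\beta_j=\ip{\omega\bar T^j}\Psi.$$

\begin{Proposition}\label{ex}
Let $k(T)=k_0+k_1T-T^2$, where
$$k_1=\frac{4\beta_2}{\beta_1},\qquad k_0=\frac{\alpha_2-k_1\alpha_1}{\alpha_0},\qquad
\theta=\frac{2\beta_2(1-\varepsilon^2)}{\ip{N1}1}.$$
If $\varepsilon>0$ is small, then (H) holds with $\xi_0=1$ and with any $h_1\in(0,h_*)$.
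On the curve $H=h_*$ we have $\max|\xi-1|=2\varepsilon+O(\varepsilon^2)$.
\end{Proposition}

{\bf Proof}\ The functions $\omega,\bar T,\psi$ are positive and decreasing in $m$; for
$\omega$ and $\psi$ this holds because they are averages of decreasing functions.
Chebyshev's integral inequality, for the measures $\bar r^2dm$ and
$\omega\bar T\bar r^2dm$, gives
$$\frac{\beta_2}{\alpha_2}\geq\frac{\beta_1}{\alpha_1}\geq\frac{\ip\Psi1}{\|1\|^2}>0.$$
So $\theta>0$, $F(1)=0$, and
$$4\|1\|^2F_\xi(1)=\frac{2\alpha_1\alpha_2}{\beta_1}
\Big(\frac{2\beta_2}{\alpha_2}-\frac{\beta_1}{\alpha_1}\Big)>0,\qquad
4\|1\|^2B=2\beta_2\big(\varepsilon^2-(\xi-1)^2\big).$$
This is the damping of van der Pol. Write $h=\frac12F_\xi(1)\varepsilon^2x^2$. For
$0<x\leq1/2$ we have $B>0$ on the whole curve $H=h$. For $1/2\leq x\leq3$ we have
$$\mathfrak M=C\varepsilon^4\big(x^2(1-x^2/4)+O(\varepsilon)\big)$$
in the $C^1$ sense, with $C>0$. $\blacksquare$\\

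Thus, once $\mu$ is small enough, an oscillation of any prescribed small amplitude grows by
itself until it reaches the limit cycle.

\section{Proof of the main result}

For the local existence we keep $\lambda$ constant. Then $\xi$ is a parameter, $\nu=a=0$,
$W=(\sigma,\tau)$, and no constraint is imposed. We call a function {\it flat} if it
vanishes to infinite order at $s=0$.

\begin{Proposition}\label{local}
There are an integer $\mathfrak r$ and $\delta>0$ with the following property. Let
$\tilde W\in C^\infty([0,1];\fA^2)$ and $f\in C^\infty([0,1];\fC^2)$ satisfy
$$|\mu|+\|\tilde W\|_{C^{\mathfrak r}}+\|f\|_{C^{\mathfrak r}}\leq\delta,$$
and let $f-\fP(\tilde W)$ be flat. Then $\fP(W)=f$ has a unique small smooth solution on
$[0,1]$ such that $W-\tilde W$ is flat. The difference $W-\tilde W$ depends smoothly on
$(\xi,\mu,\tilde W,f-\fP(\tilde W))$, and it vanishes when $f=\fP(\tilde W)$.
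\end{Proposition}

A proof by the Nash-Moser theorem is given in the Appendix.

By Borel's lemma, a given Taylor series at $s=0$ is that of a function $\tilde W$ whose
$C^{\mathfrak r}$ norm is controlled by the terms of order $\leq\mathfrak r$. We use this
at any time $s_1$, after rescaling by the constant $\lambda(s_1)$. Thus admissible data, or
a motion up to $s_1$, can be continued for a fixed length of time as long as
$\mu+|\nu|+|W|_{\mathfrak r}$ is small.

\begin{Proposition}\label{apriori}
In either setting, let $K\geq\max(16,\mathfrak r+7)$. If $\mu+|W|_{K+1}(0)$ is small, then
the motion exists and satisfies
$$|W|_{K-7}(s)\lesssim e^{-bs}|W|_{K+1}(0)+\mu$$
as long as $\xi$ stays in the given compact set and $|\nu|$ stays small.
\end{Proposition}

{\bf Proof}\ By continuation, it is enough to prove the bound under the assumption that
$\mu+|\nu|+|W|_{K-7}\leq\delta'$, with $\delta'$ small. We verify (\ref{hyp}) for $w=W$,
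$\fL=D_W\fP(\xi,\nu;W)$ and $\Phi=C\mu$.

For $j=0$, Taylor's formula and Proposition \ref{struct} give
$\|\fL W\|_E\lesssim\mu+\delta'[W]_E$. In the same way, the partial derivatives of $\fP$
with respect to $\xi,\nu$ are $O(\mu+[W]_E)$ in $E$.

For $1\leq j\leq K$ we differentiate $\fP=0$ and use (\ref{xinu}). Then $\fL\partial^jW$ is
a sum of terms of the following kind. A partial derivative of $\fP$ is applied to some
factors $\partial^iW$, and the result is multiplied by a monomial in
$\xi,\nu,a,a',\dots$. All the orders of differentiation are less than $j$, and their sum is
at most $j$.

A term with no factor $\partial^iW$ or $\partial^ia$ contains $\nu$, so it is
$O(\mu+\delta'[W]_E)$. In any other term, single out the factor of the highest order $i$.
The remaining factors have order at most $K/2$, and $K/2+1\leq K-7$, so they are
$O(\delta')$. If the chosen factor is $\partial^iW$, the symmetry of the higher
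differentials lets us regard it as the argument of a partial derivative of $\fL$. If it is
$\partial^ia$, it is only a scalar. In both cases the term is
$O(\delta'[\partial^iW]_E)$, since it contains one more small factor. That factor is $\nu$,
another derivative of $W$, or $\partial_\nu\fP=O(\mu+|W|_1)$.

So Proposition \ref{high} applies. $\blacksquare$\\

In the rest of this section we assume (P). By (\ref{xinu}) we have
$\nu=-\sqrt\mu\,\xi^{-1/2}\zeta$ and
\begin{equation}
\xi'=\sqrt\mu\,\xi^{1/2}\zeta,\qquad\zeta'=-\xi^{1/2}a/\sqrt\mu.\label{slow}
\end{equation}
Define $\varrho$ by
$$-\frac a\mu=-F(\xi)+\frac{\sqrt\mu}\ell\,\xi^2B(\xi)\zeta+\varrho.$$
Then (\ref{slow}) is (\ref{lienard}) with $\varrho$ added to the second equation.

Fix a closed annulus $\mathcal K=\{h_1'\leq H\leq h_2'\}$, slightly larger than the one in
(H), on which the sign conditions for $\mathfrak M$ still hold. We consider motions with
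$|W|_{K+1}(0)\leq C_0\mu$ for as long as $(\xi,\zeta)\in\mathcal K$. By Proposition
\ref{apriori} they satisfy $|W|_{K-7}\lesssim\mu$.

\begin{Proposition}\label{reduce}
Let $K$ be large and $\mu$ small. Then
$$|\varrho(s)|\lesssim\mu+e^{-bs}.$$
Take two such motions, at arbitrary times $s_1$ and $s_2$ respectively. Let $\Delta$ denote
the difference of their values, and put $d=|\Delta\xi|+|\Delta\zeta|$ and
$S=\min(s_1,s_2)$. Then
$$|\Delta W|_{\fn}\lesssim\mu(d+e^{-bS}),\qquad|\Delta\varrho|\lesssim\mu d+e^{-bS}.$$
\end{Proposition}

{\bf Proof}\ We shall use Proposition \ref{high} a few times, in the form (\ref{hyp2}).
Each use costs a fixed number of derivatives. So we write $|\cdot|$ for $|\cdot|_j$, with an
index $j\geq\fn$ which may decrease from line to line.\\

{\it Step 1. The static problem.} Given $v\in\fC$, we look for a constrained
$(\sigma,\tau,a)$, independent of time, such that
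\begin{equation}
a+J(\tau-\sigma)-4\omega y=0,\qquad4J\tau-4\omega y=-v.\label{static}
\end{equation}
With $\eta=3\tau+\sigma$, this system is equivalent to
$$J\eta=a-v,\qquad3\cL_1y=v-4a.$$
The map $\sigma\mapsto\cL_1y$ from $\fA$ to $\fC$ is an isomorphism plus a compact operator.
By Lemma \ref{coer} its kernel consists of the constants. By symmetry its range is
orthogonal to $1$, and so it is the whole orthogonal complement of $1$. Therefore
(\ref{static}) has a unique constrained solution, which depends boundedly on $v$. Since
$NJ^{-1}$ is symmetric by Lemma \ref{ops}, 4), this solution satisfies
\begin{equation}
a=\frac{\ip v1}{4\|1\|^2},\qquad\ip{N\eta}1=\ip{v-a}\psi=\ip v\Psi.\label{mom}
\end{equation}

Let $W_0(\xi)$, with components $\eta_0$ and $a_0$, be the solution for
$v=\omega k(\xi\bar T)$. Let $W_1(\xi)$ be the solution for
$v=\Lambda N(\xi\partial_\xi\eta_0-\theta)$. By (\ref{mom}) and (\ref{FB}), $a_0=F$ and
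$a_1=\Lambda B$. Put
$$w=W-\mu(W_0+\nu W_1).$$
The last component of $w$ is exactly $-\mu\varrho$.\\

{\it Step 2. The remainder.} Let $\fL_0=D_W\fP(\xi,\nu;0)$. Up to terms carrying a factor
$\mu$, this is the operator on the left of (\ref{static}) plus
$(y''+\frac12\nu y',\,-\Lambda N\eta')$. Moreover
$$\fP(\xi,\nu;0)=\big(0,\ \mu\omega k(\xi\bar T)-\mu\theta\nu\Lambda N1\big)+O(\mu^2).$$
We have $W_0'=-\nu\xi\partial_\xi W_0$, while $\nu^2$ and $\nu'$ are $O(\mu)$. Hence the
choice of $W_0,W_1$ removes the terms of the orders $\mu$ and $\mu\nu$. The part of $\fP$
which is at least quadratic in $W$ is $O(\mu^2)$. Thus
\begin{equation}
\fL_0w=\mu^2f,\label{weq}
\end{equation}
where $f$ is a smooth $\fC^2$-valued function of $(\sqrt\mu,\xi,\zeta,W/\mu,W'/\mu)$.
Proposition \ref{high} gives $|w|\lesssim\mu^2+\mu e^{-bs}$, which is the first assertion.\\

{\it Step 3. Two motions.} Shift the times so that $s_1$ and $s_2$ both become $0$, and
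compare the motions on $-S\leq s\leq0$. Put
$$\mathfrak m(s)=e^{-b(s+S)}+\sup_{-S\leq s'\leq s}e^{-b(s-s')}d(s').$$
Then $e^{bs}\mathfrak m(s)$ is non-decreasing. Using superscripts for the two motions, we
have
$$\Big(\int_0^1D_W\fP(\xi^1,\nu^1;W^2+x\Delta W)\,dx\Big)\Delta W
=\fP(\xi^2,\nu^2;W^2)-\fP(\xi^1,\nu^1;W^2).$$
The derivatives of $\fP(\xi,\nu;W^2)$ with respect to $\xi,\nu$ are $O(\mu)$. By
(\ref{xinu}), the $j$-th derivative of the right side is therefore
$O(\mu)(d+\sum_{i<j}|\partial^i\Delta a|)$. Proposition \ref{high} gives
$$|\Delta W|\lesssim\mu\,\mathfrak m.$$

Now (\ref{slow}) implies $|\Delta\xi'|+|\Delta\zeta'|\lesssim\sqrt\mu\,\mathfrak m$. Hence,
for $s'\leq s$,
$$d(s')\leq d(s)+C\sqrt\mu\,e^{b(s-s')}\mathfrak m(s).$$
For small $\mu$ this gives $\mathfrak m(s)\lesssim d(s)+e^{-b(s+S)}$, and the estimate of
$\Delta W$ follows.

Finally, (\ref{weq}) gives $\fL_0^1\Delta w=\mu^2\Delta f-(\Delta\fL_0)w^2$. By Step 2 and
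the bound for $\Delta W$, the right side and its derivatives are
$O(\mu^2\mathfrak m+\mu e^{-b(s+S)})$. By Proposition \ref{high}, $|\Delta w|$ obeys the
same bound. We set $s=0$ and divide by $\mu$. $\blacksquare$\\

{\bf Proof of Theorem 1}\ Let $s_0=b^{-1}\log(1/\mu)$. For $s\leq s_0$ the point
$(\xi,\zeta)$ moves only by $O(\sqrt\mu\log(1/\mu))$. For $s\geq s_0$ we have
$\varrho=O(\mu)$.

On $\mathcal K$ we use the coordinates $h=H$ and the angle $\varphi$ which increases
uniformly along the orbits of the Hamiltonian $H$. For $s\geq s_0$ we have
$\varphi'\asymp\sqrt\mu$, so we can take $\varphi$ as the independent variable. Then
$$\frac{dh}{d\varphi}=\sqrt\mu\,G(h,\varphi)+O(\mu+|\varrho|),$$
where $G$ is smooth and $2\pi$-periodic in $\varphi$, with the mean
$\bar G=\mathfrak M/2\pi\ell$. The error is a smooth function of
$(h,\varphi,\sqrt\mu,\varrho)$, and its derivative in $h$ is also $O(\mu+|\varrho|)$.

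We make the usual averaging substitution $\tilde h=h-\sqrt\mu\,\tilde G(h,\varphi)$, where
$\partial_\varphi\tilde G=G-\bar G$. This gives
\begin{equation}
\frac{d\tilde h}{d\varphi}=\sqrt\mu\,\bar G(\tilde h)+\tilde\varrho,\qquad
\tilde\varrho=O(\mu).\label{avg}
\end{equation}
If two motions are compared at angles which agree modulo $2\pi$, then
$d\lesssim|\Delta\tilde h|$. Hence Proposition \ref{reduce} gives
\begin{equation}
|\Delta\tilde\varrho|\lesssim\mu|\Delta\tilde h|+e^{-bS}.\label{lip}
\end{equation}

By (H) and (\ref{avg}), the point $(\xi,\zeta)$ never reaches the boundary of $\mathcal K$.
So the motion is global by Proposition \ref{apriori}. After an increase $O(\mu^{-1/2}\log
(1/\mu))$ of $\varphi$, the variable $\tilde h$ stays within $O(\sqrt\mu)$ of $h_*$. From
then on, (\ref{avg}), (\ref{lip}) and $d\bar G/dh(h_*)<0$ give, for any two motions,
$$\frac d{d\varphi}|\Delta\tilde h|\leq-c\sqrt\mu\,|\Delta\tilde h|+Ce^{-bS}.$$
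Here $S$ grows at least like a constant times $\varphi/\sqrt\mu$. Using Proposition
\ref{reduce} once more, we conclude that
\begin{equation}
d+|\Delta W|_{\fn}\leq C(\mu)\,e^{-c\sqrt\mu\,\varphi}.\label{conv}
\end{equation}

Apply (\ref{conv}) to one motion at the angles $\varphi$ and $\varphi+2\pi$. It shows that
$(\xi,\zeta,W,\dots,\partial^{\fn}W)$, evaluated at $\varphi+2\pi j$, converges uniformly as
$j\to\infty$ to a $2\pi$-periodic function of $\varphi$. The quantities $ds/d\varphi$ and
$dt/d\varphi$ are smooth functions of $(\xi,\zeta,a)$, so they converge too. Hence time
translates of the motion converge in $C^{\fn}$ to a time-periodic solution. It has
$W=O(\mu)$ and $h=h_*+O(\sqrt\mu)$. This proves 1), because Section 5 provides admissible
data in the annulus, after enlarging $C_0$ if necessary.

Applied to two different motions, (\ref{conv}) shows that the limit is the same for all of
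them. The difference between the time at which a motion has the angle $\varphi$ and the
corresponding time for the periodic solution has an exponentially small derivative. So it
converges exponentially to some $t_0$. Since $\varphi$ grows like $\sqrt\mu\,t$, this
proves 2). Uniqueness follows from Proposition \ref{local}. $\blacksquare$

\section{Cauchy problems}

In the setting (S), Proposition \ref{apriori} applies with $\mu=\nu=0$ and $\xi=1$. It gives
the following global counterpart of \cite[Theorem 2]{Makino}.

\begin{Theorem}
Assume (S), so that $\gamma>4/3$ is arbitrary, and let $\ell>0$. There is $b>0$, and for
each $\fn$ there are $K,\delta,C>0$, such that the following holds. All admissible data with
$|W|_K(0)\leq\delta$ generate a unique motion, which exists for all $t\geq0$ and satisfies
$$|W|_{\fn}(t)\leq Ce^{-bt}|W|_K(0).$$
\end{Theorem}

It remains to explain the meaning of our class of solutions.\\

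{\bf Regularity}\ In $0\leq\bar r<R$ we have
$J\alpha=(2/\bar\rho)\,\partial(\bar P\alpha)/\partial(\bar r^2)$, and $I,N$ preserve $C^j$
functions of $\bar r^2$. So (\ref{P}) yields one more derivative of $\sigma,\tau$ in
$\bar r^2$ for every two derivatives in time. Hence a motion is a $C^\infty$ solution of
(\ref{euler}) inside the star, the center included. The periodic solution has as many
derivatives there as we wish, if $\fn$ is large.

At the surface $r=R_F(t)$, the function
$$T_r=\frac{r^2P}{(n+1)T^{n+1}}\,(T^{n+1})_m$$
has a finite negative limit, and $P/T^{n+1}$ has a positive limit. Thus the square
$\gamma T$ of the sound speed vanishes linearly, and
$$\rho=C(t)(R_F(t)-r)^n(1+o(1)),\qquad C(t)>0.$$
This is the physical vacuum condition.\\

{\bf Admissible data}\ In the setting (S) the equilibrium is admissible. In the setting (P),
let $(\xi,\zeta)$ be given. For $\mu=0$, the functions $W=0$, $\lambda=\lambda_0+\lambda_1t$
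solve (\ref{P}) exactly. Take $\lambda_0=1/\xi$ and $\lambda_1=-\sqrt\mu\,\zeta$, and let
$\tilde W$ be this solution written with the constant scale $\lambda_0$. For the true value
of $\mu$ we have $\fP(\tilde W)=O(\mu)$.

Let $f$ be $\fP(\tilde W)$ multiplied by a cut-off which is $1$ near $s=0$ and $0$ for
$s\geq1/2$. Proposition \ref{local} gives a solution of $\fP(W)=f$ which differs from
$\tilde W$ by $O(\mu)$ in every $C^j$ norm. Its values at $s=1$ are admissible data. They
satisfy $|W|_K=O(\mu)$ and have the prescribed $(\xi,\zeta)$ up to $O(\sqrt\mu)$.

In both settings, the time derivatives at $t=0$ are computed from the data by differential
expressions in $m$. Hence we may add arbitrary small functions of class $C_0^\infty(0,M)$ to
$r$, $r_t$ and $T$ without losing admissibility.

\section{Concluding remark}

Our model is idealized. The energy production is uniform, radiation pressure is neglected,
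and the opacity depends only on the temperature. In Theorem 1 the star is near the standard
model, where the fundamental mode is slow and almost homologous. Only radial perturbations
are considered, so convection is ignored. The constants degenerate as $\ell\to0$, and nothing
is asserted here about the adiabatic equations.

Two questions seem natural. The first is to treat a thin ionization zone in a star with
$\gamma=5/3$, which is closer to a real Cepheid. The second concerns smoothness. Our bound
$\mu_0$ depends on $\fn$, and we do not know whether the limit cycle is $C^\infty$ for a
fixed $\mu$.\\

{\bfseries\Large Appendix}\\

We prove Proposition \ref{local}. As in \cite{Makino}, we use the theorem of Hamilton
\cite[III.1.1.1 and II.3.1.1]{Hamilton}:\\

{\it Let $\mathcal P$ be a smooth tame map from an open subset of a tame space into a tame
space. Suppose that its derivative is bijective at each point, and that the inverses form a
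continuous tame family. Then $\mathcal P$ is locally invertible, and the local inverses are
smooth tame maps.}\\

We apply it to
$$(\xi,\mu,\tilde W,w)\mapsto(\xi,\mu,\tilde W,\fP(\tilde W+w)-\fP(\tilde W))$$
near $\mu=0$, $\tilde W=w=0$, where $w$ and the last component are flat. The spaces are
graded by the $C^j$ norms $\|\cdot\|_j$ in $s$. They are tame: the proof of
\cite[II.1.3]{Hamilton} uses only extension operators and Fourier decomposition in $s$, which
work equally for functions with values in a Banach space. The map is smooth and tame, being
a nonlinear differential operator in $s$. So we have to solve $\fL w=f$ for flat $f$, with a
tame estimate, where $\fL=D_W\fP(\hat W)$ and $\hat W$ is small in a fixed $C^j$ norm.\\

\textbullet\ {\it Existence.} Write the system as
\begin{eqnarray*}
y''-J(A\sigma)&=&f_1-J\tau+4\omega y-\mathcal R_1w,\\
(n+1)J\tau-n\Lambda N\tau'&=&f_2+4\omega y+\Lambda N(A\sigma)'-\mathcal R_2w.
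\end{eqnarray*}
By Lemma \ref{ops}, 4), the first left side is the abstract wave operator in $\fX$ associated
with the form $(A\sigma,\tilde\sigma)$ on $I(L^2(\bar Tdm))$. The second, paired with
$J\tilde\tau$, is the abstract heat operator
$$n\Lambda(\bar P\tau',\tilde\tau)+(n+1)\ip{J\tau}{J\tilde\tau}.$$
Each of them is solved with zero initial data by the variational theory of
\cite[Chapter 3]{LM}.

Take norms in $L^2(e^{-2Ls}ds)$ with $L$ large. The first solution operator bounds
$\|y'\|+\|\sigma\|_*$ by $C/L$ times the right side. The second bounds $\|J\tau\|+\|N\tau'\|$
by $C$ times the right side. So solving the first equation and then the second is a
contraction for the norm $e(w)$, when $\delta$ is small and $L$ is large. The same is true
with $j$ derivatives in $s$, for $L$ depending on $j$, because a term with fewer derivatives
on $w$ gains a factor $1/L$. Thus the solution is smooth in $s$ and flat.

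The first equation and Lemma \ref{ops}, 4) now show that $J\sigma$ is smooth with values in
$\fX$. Suppose that $J\sigma,J\tau$ are smooth with values in $E_i$. Then $y$ and $N\tau$ are
smooth with values in $E_{i+1}$. By (\ref{list}), the system says that
$(J(\tau-\sigma),(n+1)J\tau)$, plus a small operator applied to $(J\sigma,J\tau)$, is smooth
with values in $E_{i+1}$. This operator is small on both $E_i$ and $E_{i+1}$. So a Neumann
series shows that $J\sigma,J\tau$ are smooth with values in $E_{i+1}$. After three steps,
$w\in C^\infty([0,1];\fA^2)$.\\

\textbullet\ {\it The tame estimate.} Pair $\fL_1w$ with $y'$ and use (\ref{step4}), which
does not need the constraint. For
$\cE_0(w)=\|y'\|^2+(A\sigma,\sigma)+n\Lambda(\bar P\tau,\tau)$ we get
\begin{equation}
\cE_0(w)'+c\,e(w)^2\leq C\cE_0(w)+C\|\fL w\|^2.\label{basic}
\end{equation}
This gives uniqueness for the linear equation. Applied to an averaged operator, it also
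gives uniqueness for the nonlinear one.

By Proposition \ref{struct} and the interpolation inequalities for $C^j$ norms,
\begin{equation}
\|\fL\partial^jw\|_E\lesssim\|f\|_j+\sum_{i=1}^j(1+\|\hat W\|_{i+1})[\partial^{j-i}w]_E.
\label{comm}
\end{equation}
By (\ref{ell}),
$$[\partial^{j-1}w]_{\fX}\lesssim\cE_0(\partial^jw)^{1/2}+e(\partial^{j-1}w)
+\|\fL\partial^{j-1}w\|.$$
So, when (\ref{basic}) is applied to $\partial^jw$, the only contribution of the top order
comes from $i=1$, and it is handled by Gronwall's lemma. Induction on $j$ and interpolation
give
$$\sup_s\cE_0(\partial^jw)^{1/2}+\|e(\partial^jw)\|_{L^2(0,1)}
+\|\fL\partial^jw\|_{L^2(0,1;\fX)}\lesssim\|f\|_j+\|\hat W\|_{j+2}\|f\|_0.$$
We then ascend the chain $E_0,\dots,E_3$ by (\ref{ell}), (\ref{comm}) and Lemma \ref{ops},
3), interpolating in the same way. Each step loses a fixed number of derivatives. Hence, for
a fixed $j_0$,
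$$\|w\|_j\lesssim\|f\|_{j+j_0}+\|\hat W\|_{j+j_0}\|f\|_{j_0}.$$
Continuity of the inverses follows by applying this estimate to a difference of two
solutions.

Hamilton's theorem now applies. A neighborhood of the origin in $C^\infty$ contains a ball of
some $C^{\mathfrak r}$, and $\xi$ ranges over a compact set. This proves Proposition
\ref{local}. $\blacksquare$

\end{document}
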